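\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[hmargin=2cm,vmargin=2cm]{geometry}
\numberwithin{equation}{section}
\newtheorem*{main}{Theorem}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{lemma}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{nota}[theo]{Notation}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\sHom}{\operatorname{\underline{Hom}}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\gfd}{\operatorname{gfd}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\dd}{\mathbf{d}}

\title[Growth of tilting modules]{Quasi-polynomial growth of tilting modules for $\GL_3$ and in characteristic two}
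\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{20G05, 20C30, 20C20}
\keywords{Tilting module, stable homomorphism, tensor power, decomposition number}

\begin{document}

\begin{abstract}
We prove that the indecomposable tilting modules of degree $n$ for $\GL_3$ have dimension at most $\exp(C(\log n)^3)$ in any fixed characteristic. The decomposition numbers of symmetric groups for three-part partitions therefore do not have the exponential growth predicted by Lusztig and Williamson. In characteristic two we obtain a quasi-polynomial bound for every $\GL_d$, and hence for the indecomposable summands of the tensor powers of any finite-dimensional representation of any group. The proofs use stable homomorphisms over the first Frobenius kernel.
\end{abstract}

\maketitle

\section*{Introduction}

Let $V$ be a $d$-dimensional representation of a group. How large can an indecomposable summand of $V^{\otimes n}$ be? The universal case is that of $\GL(V)$, where the summands are indecomposable tilting modules $T(\lambda)$. In characteristic zero their dimensions are polynomially bounded in $n$. In characteristic $p$ the same is true for $d=2$, by the tensor product formula of Donkin \cite{Do}. For $d\geq3$ that formula misses infinitely many weights near the walls of the dominant chamber. The characters of the corresponding modules are given by $p$-Kazhdan--Lusztig polynomials \cite{RW}, but we know of no earlier subexponential bound for their dimensions. By \cite{Do,Er}, they also determine the decomposition numbers of symmetric groups for partitions with at most $d$ parts.

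For $d=3$, Lusztig and Williamson \cite{LW} proposed a description of the second generation of these characters in terms of billiards. Their conjecture implies that decomposition numbers grow exponentially with the weight of the block. Further computations later led Jensen \cite{Je} to correct the billiards rule. We show that, whatever the correct rule may be, exponential growth does not occur for any fixed prime.

\begin{main}
Assume that $d=3$ or that $p=2$. There is a constant $C$, depending on $d$ and $p$, such that the indecomposable tilting modules for $\GL_d$ satisfy
\[\dim T(\lambda)\leq\exp\big(C(\log n)^{\lfloor d/2\rfloor+2}\big)\]
whenever $n\geq2$ and $|\lambda_1|+\dots+|\lambda_d|\leq n$.
\end{main}

We do not settle the case where $p$ is odd and $d\geq4$, although Theorem \ref{thm:reduction} reduces it to a question about the first Frobenius kernel. Nor do we claim that the exponent is optimal.

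The method comes from the work of Erdmann, Green, Snashall and Taillefer \cite{EGST} on Drinfeld doubles. They decompose a tensor product by measuring the socle of its core (its non-projective part) with stable homomorphisms, and then deciding which extensions split after tensoring. We follow the same two steps with estimates in place of equalities. Stable homomorphisms bound the core of a module over the Frobenius kernel in terms of its restrictions to root subgroups. A coresolution that splits after tensoring with the Steinberg module then shows that the projective part of a minimal complex of tilting modules is controlled by its core and its cohomology.

Section \ref{sec:prelim} collects the facts we need on tilting complexes. Sections \ref{sec:core} and \ref{sec:St} carry out the two steps above, for all $d$ and $p$. The main theorem is proved for odd $p$ in Section \ref{sec:three} (Theorem \ref{thm:three}) and for $p=2$ in Section \ref{sec:two} (Theorem \ref{thm:two}). Section \ref{sec:app} gives the consequences for symmetric groups and for tensor powers.

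We work over an algebraically closed field $k$ of characteristic $p>0$, and representations are finite-dimensional. Our general reference is \cite{Ja}, in particular Chapters II.A and II.E for truncated categories and tilting modules.

\section{Tilting complexes for general linear groups}\label{sec:prelim}

Until the end of Section \ref{sec:St}, $G$ is a product of general linear groups, with diagonal torus $\TT$ and Frobenius kernels $G_r$. We write $L(\lambda)$, $\Delta(\lambda)$ and $\nabla(\lambda)$ for the simple, Weyl and induced modules, and $M^{(r)}$ for Frobenius twists.

\begin{nota}
Set $|\lambda|=\sum|\lambda_i|$. The \emph{level} of a module is the maximum of $|\lambda|$ over its weights. The letter $n$ denotes an integer $\geq2$. The letter $C$ denotes a constant depending only on $G$ and $p$, which may change from one occurrence to the next, and $Q_e=Q_e(n)$ denotes a function of the form $\exp(C(\log n)^e)$. Thus $Q_1$ stands for a polynomial bound. We write $M\mid N$ if $M$ is isomorphic to a direct summand of $N$.
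\end{nota}

\subsection{Minimal complexes}
The modules of level $\leq n$ are the modules over a quasi-hereditary algebra $\mathcal S(n)$ of dimension $\sum_{|\lambda|\leq n}(\dim\Delta(\lambda))^2\leq Q_1$. Tensor products of tilting modules are tilting, and the bounded derived category $D^b(G)$ is equivalent to the bounded homotopy category of tilting modules. Each object $Y$ is therefore represented by a unique \emph{minimal complex}, that is, a complex of tilting modules whose differentials are radical morphisms (see \cite{Gr}). We denote by $\Sigma Y$ the direct sum of its terms. If $Y$ is a module of level $\leq n$, then so is $\Sigma Y$. Moreover,
\begin{equation}\label{eq:Sigma}
\Sigma(Y\otimes Z)\mid\Sigma Y\otimes\Sigma Z,\qquad
\Sigma Y\mid\Sigma Y'\oplus\Sigma Y''\ \text{ for a triangle }Y'\to Y\to Y''\to Y'[1].
\end{equation}
Since $T(\lambda)\mid\Sigma L(\lambda)$ and $\dim L(\lambda)\leq Q_1$ for $|\lambda|\leq n$, the main theorem will follow from a bound for $\dim\Sigma M$.

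For an indecomposable tilting module $P$ and a tilting module $T$, put $m_P(T)=\Hom_G(P,T)/\operatorname{rad}(P,T)$. This is an additive functor of $T$, and its dimension is the multiplicity $[T:P]$ of $P$ as a summand. For a complex $X$ of tilting modules, put $m_P^j(X)=H^j(m_P(X))$. These are cohomological functors on the homotopy category, and $\sum_j\dim m_P^j(Y)=[\Sigma Y:P]$ for $Y\in D^b(G)$.

\subsection{Two cohomological estimates}
Put $\kappa=1-1/d$, where $d\geq2$ is an upper bound for the sizes of the factors of $G$. Let $\gfd M$ be the largest $i$ such that $\Ext^i_G(\Delta(\mu),M)\neq0$ for some $\mu$. This is the shortest length of a coresolution of $M$ by modules with good filtrations, so it is subadditive on tensor products.

\begin{lemma}\label{lem:gfd}
If $M$ has level $\leq n$, then $\gfd M\leq\kappa n$, and the minimal complex of $M$ lies in degrees $[-\kappa n,\kappa n]$.
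\end{lemma}

\begin{proof}
First let $G=\GL(V)$. As in \cite{To}, the bar complex of the exterior algebra gives a coresolution of the divided power $\Gamma^aV$ whose term of degree $i$ is a sum of tilting modules $\Lambda^{a_1}V\otimes\dots\otimes\Lambda^{a_{a-i}}V$ with $\sum a_j=a$. This term vanishes if $d(a-i)<a$, so $\gfd\Gamma^aV\leq\kappa a$. A polynomial module of degree $a$ has a finite resolution by summands of sums of tensor products of divided powers, so it too satisfies this bound. The same holds with $V^*$ in place of $V$.

Write a dominant weight as the sum $\lambda=\lambda^++\lambda^-$ of its positive and negative parts. Then $\Delta(\lambda)$ embeds in $\Delta(\lambda^+)\otimes\Delta(\lambda^-)$, and the cokernel has a filtration by modules $\Delta(\nu)$ with $\nu\neq\lambda$. Each $\nu$ is the sum of the highest weight of either factor and a weight of the other. Hence $\lambda_i^-\leq\nu_i\leq\lambda_i^+$ for all $i$. As $\sum\nu_i=\sum\lambda_i$, this gives $|\nu|\leq|\lambda|-2$. Since $2\kappa\geq1$, induction yields $\gfd\Delta(\lambda)\leq\kappa|\lambda|$.

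By subadditivity this holds for any $G$. The bound passes to simple modules by induction on the dominance order, and then to all modules. If the minimal complex $X$ of $M$ has top degree $t$, then $\Ext^t_G(X^t,M)\neq0$, so $t\leq\kappa n$. The lower bound is dual.
\end{proof}

\begin{lemma}\label{lem:coh}
If $M$ has level $\leq n$, then $\sum_i\dim H^i(G,M)\leq Q_2\dim M$.
\end{lemma}

\begin{proof}
Let $B=\TT U$ be a Borel subgroup. As $H^*(G,M)=H^*(B,M)$, it suffices to bound the weight spaces $H^*(U,k)_\lambda$ for $|\lambda|\leq n$. A central series shows that $H^*(U,k)$ is a $\TT$-subquotient of the tensor product of the cohomology rings of the root subgroups. The ring belonging to $\alpha$ is graded-commutative, and is generated by at most two elements of weight $-p^j\alpha$ for each $j\geq0$ \cite[I.4.27]{Ja}. A monomial of weight $\lambda$ thus uses only generators from a fixed set of size $C\log n$, with exponents at most $Cn$.
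\end{proof}

\subsection{The Steinberg module}
Let $\St=L((p-1)\rho)$, where $\rho=(a-1,\dots,1,0)$ on a factor $\GL_a$. Let $\J$ be the class of direct summands of the modules $\St\otimes T$ with $T$ tilting. By \cite[II.E.8]{Ja}, $T(\lambda)$ is in $\J$ if and only if it is $G_1$-projective, if and only if $\lambda-(p-1)\rho$ is dominant. For every $Y\in D^b(G)$, the object $\St\otimes Y$ lies in the homotopy category $K^b(\J)$.

\begin{lemma}\label{lem:twist}
There is a tilting module $Z_0$ with the following property. If $M$ has level $\leq n$, then the minimal complex of $\St\otimes M$ lies in degrees $\geq-\kappa n/p-C$, and
\[\Sigma(\St\otimes M)\mid\St\otimes Z_0\otimes(\Sigma M')^{(1)}\]
for a module $M'$ of level $\leq n/p+C$ with $\dim M'\leq\dim M$.
\end{lemma}

\begin{proof}
By Steinberg's tensor product theorem, the composition factors of $M$ have the form $L_0\otimes L_1^{(1)}$, where $L_0$ belongs to a fixed finite set and $L_1$ has level $\leq n/p+C$. The exact functor $\St\otimes(-)^{(1)}$ preserves tilting modules \cite[II.3.19]{Ja}. Let $Z_0$ be the sum of the $\Sigma L_0$ over this finite set, and let $M'$ be the sum of the $L_1$ over the composition factors of $M$. Now apply \eqref{eq:Sigma} and Lemma \ref{lem:gfd}.
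\end{proof}

The next construction is adapted from the $p$-complexes of Troesch.

\begin{prop}\label{prop:res}
There is an exact sequence of $G$-modules
\[0\to k\to\St\otimes N_0\to\St\otimes N_1\to\cdots\]
in which $N_a$ has level $\leq pa+C$ and dimension $\leq(a+2)^C$.
\end{prop}

\begin{proof}
Taking tensor products of complexes, we may assume that $G=\GL(V)$. Let $\partial$ be the derivation of $k[x_0,\dots,x_{p-1}]$ given by $\partial x_i=x_{i+1}$, where $x_p=0$. By \cite{Tr}, the quotient of this algebra by the subspace $k[x_0^p]$ is free over $k[\partial]/(\partial^p)$. Free modules are injective, so for $c\in k$ the snake lemma shows that the quotient of $k[x_0,\dots,x_{p-1}]/(x_0^p-c)$ by the constants is also free.

Take matrices of indeterminates $X_0,\dots,X_{p-1}$ of size $\dim V$, give the entries of $X_i$ degree $i$, and set
\[A=k[X_0,\dots,X_{p-1}]\big/\big((X_0)_{ij}^p-\delta_{ij}\big)=k[G_1]\otimes k[X_1,\dots,X_{p-1}].\]
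This is a tensor product of the algebras just considered, so $A/k$ is free over $k[\partial]/(\partial^p)$. Hence
\[0\to k\to A^0\xrightarrow{\partial}A^1\xrightarrow{\partial^{p-1}}A^p\xrightarrow{\partial}A^{p+1}\to\cdots\]
is exact. It is equivariant for the group scheme $H$ of pairs $(g,h)\in G\times G$ with the same image under Frobenius, acting by $X_i\mapsto gX_ih^{-1}$. This group scheme is the semidirect product of $1\times G_1$ and the diagonal copy of $G$.

Let $H$ act on $E=\St\otimes\St^*$ through $h$. The functor $(-\otimes E)^{1\times G_1}$ is exact because $E$ is $G_1$-injective, and it sends $k$ to $k$ because $\St$ is simple over $G_1$. For any $H$-module $W$, evaluation at the identity is an isomorphism of $G$-modules $(k[G_1]\otimes W)^{1\times G_1}\cong W$. We therefore obtain a coresolution of $k$ whose $a$-th term is the tensor product of $E$ with a homogeneous component of $k[X_1,\dots,X_{p-1}]$ of degree at most $pa/2$. Each variable has degree at least $1$ and weight of norm at most $2$, and the bounds follow.
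\end{proof}

\section{Dimension of the core of a module over the Frobenius kernel}\label{sec:core}

For a $G$-module $M$, let $c(M)$ be the dimension of the core of $M|_{G_1}$, that is, of the sum of its non-projective indecomposable summands. For a root $\alpha$, define $c_\alpha(M)$ in the same way using the restricted enveloping algebra $u(\g_\alpha)\cong k[x]/(x^p)$. The following is a quantitative version of the projectivity criterion of Cline, Parshall and Scott \cite{CPS}.

\begin{prop}\label{prop:core}
If $M$ has level $\leq n$, then $c(M)\leq Q_1\sum_\alpha c_\alpha(M)$.
\end{prop}

We use two facts about support varieties. The variety of a $G_1$-module is the cone formed by $0$ and the $x\in\g$ with $x^{[p]}=0$ that do not act freely, and the variety of a tensor product is the intersection of the varieties. First, there is an equivariant map $\g^{*(1)}\to H^2(G_1,k)$, and the cone of the class attached to a linear form has as its variety the corresponding hyperplane section \cite{FP}. Second, if the variety of $Z$ is contained in that of $W$, then $Z$ lies in the thick tensor ideal of the stable category generated by $W$ \cite{BIKP}.

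\begin{proof}
We may assume that $G$ is not a torus. Put $c'=\sum_\alpha c_\alpha(M)$. For a $G_1\TT$-module $Z$, consider the $\TT$-module $h(Z)=\sHom_{G_1}(Z,M)$ of stable homomorphisms. If $Z$ is simple, then $\dim h(Z)$ is the multiplicity of $Z$ in the socle of the core of $M$. The core embeds in the injective hull of its socle, so it is enough to prove the following claim.

\emph{If $I$ is a non-empty set of roots and the variety of $Z$ lies in $\operatorname{Lie}\TT+\sum_{\alpha\in I}\g_\alpha$, then $\dim h(Z)\leq C_Z\,n^{|I|-1}c'$, with $C_Z$ independent of $M$ and $n$.}

Suppose that $I=\{\alpha\}$. The variety of $Z$ consists of nilpotent elements, so it lies in $\g_\alpha$. This line is in the variety of $W=u(\g)\otimes_{u(\g_\alpha)}k$. Hence $Z$ is obtained, in the stable category of $G_1$, from finitely many modules $W\otimes Z'$ by finitely many cones and direct summands. By adjunction,
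\[\dim\sHom_{G_1}(W\otimes Z',M)=\dim\sHom_{u(\g_\alpha)}(Z',M)\leq c_\alpha(M)\dim Z',\]
which proves the claim in this case.

Now let $\alpha\neq\beta$ be in $I$. The $\alpha$-coordinate on $\g$ gives a $G_1\TT$-map $\Omega^2k\to k_{p\alpha}$. Let $K_\alpha$ be its cone. There is an exact sequence of $\TT$-modules
\[h(Z\otimes K_\alpha)\to h(Z)\otimes k_{-p\alpha}\to h(Z\otimes\Omega^2k)\to h(Z\otimes\Omega K_\alpha),\]
and the induction hypothesis for $I\setminus\{\alpha\}$ applies to the outer terms. The sequence for $\beta$ has the same third term. Writing $\|\cdot\|$ for the sum of the absolute values of the coefficients of a character, we deduce that
\[\|(1-e^{\gamma})\ch h(Z)\|\leq C_Z\,n^{|I|-2}c',\qquad\gamma=p\alpha-p\beta\neq0.\]
The weights of $h(Z)$ have norm at most $C_Zn$. Thus for some $N\leq C_Zn$ (enlarging $C_Z$), the characters $\ch h(Z)$ and $e^{N\gamma}\ch h(Z)$ have disjoint supports. Then
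\[2\dim h(Z)=\|(1-e^{N\gamma})\ch h(Z)\|\leq N\,\|(1-e^\gamma)\ch h(Z)\|.\qedhere\]
\end{proof}

\section{The tensor product of a tilting complex with the Steinberg module}\label{sec:St}

In this section we show that a bound for $c(\Sigma M)$ implies a bound for $\dim\Sigma M$. We use a relative injective resolution, in the sense of \cite{CP}.

Let $E=\St\otimes\St^*$. The coevaluation $k\to E$ splits after tensoring with any module in $\J$. Splicing the sequences $0\to(E/k)^{\otimes j}\to(E/k)^{\otimes j}\otimes E\to(E/k)^{\otimes(j+1)}\to0$ therefore gives a complex $R$ with terms $R^j=(E/k)^{\otimes j}\otimes E\in\J$ for $j\geq0$, together with a map $k\to R$ which becomes a homotopy equivalence after tensoring with any object of $K^b(\J)$. For an indecomposable $P\in\J$ and a bounded complex $X$ of tilting modules, set
\[b_P^j(X)=m_P^j(R\otimes X).\]
These are cohomological functors on $D^b(G)$. The natural map $m_P^j\to b_P^j$ is an isomorphism on $K^b(\J)$. In this section $P$ always denotes an indecomposable module in $\J$.

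\begin{lemma}\label{lem:approx}
If $T$ is tilting and $T'=\bigoplus_PP^{\oplus\dim b_P^0(T)}$, then $\St\otimes T\mid\St\otimes T'$.
\end{lemma}

\begin{proof}
Remove a contractible summand from $R\otimes T$ to make its first differential radical. The remaining complex lies in degrees $\geq0$ and starts with $T'$. Its tensor product with $\St$ is homotopy equivalent to $\St\otimes T$.
\end{proof}

\begin{lemma}\label{lem:b}
There is a module $N$ of level $\leq Cn$ and dimension $\leq Q_1$ such that
\[\dim b_P^j(M)\leq[\Sigma(\St\otimes N\otimes M):P]\]
for all $P$, all $j\leq2n$ and all modules $M$ of level $\leq n$.
\end{lemma}

\begin{proof}
Truncate the sequence of Proposition \ref{prop:res} to
\begin{equation}\label{eq:trunc}
0\to k\to\St\otimes N_0\to\dots\to\St\otimes N_{m-1}\to W_m\to0.
\end{equation}
The module $W_m$ has level $\leq pm+C$. Put $Y=W_m\otimes M[-m]$. By Lemma \ref{lem:twist}, the minimal complex of $\St\otimes Y$ lies in degrees $\geq(1-\kappa)m-n-C$. As $\kappa<1$, we can choose $m\leq Cn$ so that this number exceeds $2n$. The same bound on degrees then holds for each $R^a\otimes Y$, since $R^a\in\J$. As $R$ lies in degrees $\geq0$, it follows that $b_P^j(Y)=0$ for $j\leq2n$. Tensoring \eqref{eq:trunc} with $M$ now gives
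\[\dim b_P^j(M)\leq\sum_{a<m}\dim b_P^{j-a}(\St\otimes N_a\otimes M)=\sum_{a<m}\dim m_P^{j-a}(\St\otimes N_a\otimes M).\]
Take $N=\bigoplus_{a<m}N_a$.
\end{proof}

The next lemma replaces a tilting module by a module not much larger than its core.

\begin{lemma}\label{lem:sharp}
Let $T$ be a tilting module of level $\leq n$ with no non-zero summand in $\J$. There is a module $T^\sharp$ of level $\leq n$ and dimension $\leq Q_2\,c(T)$ such that $\dim b_P^j(T)\leq\dim b_P^j(T^\sharp)$ for all $P$ and $j$.
\end{lemma}

\begin{proof}
Dualising \eqref{eq:trunc} and tensoring with $T$ gives a triangle
\[K\to T\xrightarrow{\xi}Y=W_m^*\otimes T[m]\to K[1]\]
with $K\in K^b(\J)$. The map $b_P^j(K)\to b_P^j(T)$ is zero, because $b_P^j(K)=m_P^j(K)$ and so it factors through $m_P^j(T)=0$. Hence $b_P^j(\xi)$ is injective. It remains to factor $\xi$ through a suitable module.

Let $L$ be simple of level $\leq n$. The space $\Hom_{D^b(G)}(L,Y)=\Ext^m_G(L,W_m^*\otimes T)$ is filtered by subquotients of the terms
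\[H^{m-i}\big(G,\Ext^i_{G_1}(L,W_m^*\otimes T)^{(-1)}\big),\qquad0\leq i\leq m,\]
of the Lyndon--Hochschild--Serre spectral sequence. For $i=0$ the coefficient module has level $\leq m+n+C$. Choose $m\leq Cn$ with $\kappa(m+n+C)<m$. This term then vanishes by Lemma \ref{lem:gfd}. For $i>0$ the coefficient module is a space of stable homomorphisms, so its dimension depends only on the core of $T$. Computing it with Proposition \ref{prop:res}, we see that it has dimension $\leq Q_1c(T)$ and level $\leq Cn$. Lemma \ref{lem:coh} gives
\[\dim\Hom_{D^b(G)}(L,Y)\leq Q_2\,c(T).\]

The algebra $\mathcal S(n)$ has finite global dimension, and $\bigoplus_j\Hom_{D^b(G)}(X,Y[j])$ is finite-dimensional for every $X\in D^b(\mathcal S(n))$. By \cite{BK}, the functor $\Hom_{D^b(G)}(-,Y)$ on $D^b(\mathcal S(n))$ is therefore representable. Represent it by a minimal complex $I$ of injective $\mathcal S(n)$-modules. The last inequality bounds the multiplicities in the socle of $I^0$, so $\dim I^0\leq Q_2c(T)$. Finally, $\xi$ factors through a chain map $T\to I$, hence through $T^\sharp=\ker(I^0\to I^1)$.
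\end{proof}

\begin{prop}\label{prop:step}
There is a module $Z$, depending only on $G$, with the following property. Let $X$ be a complex of tilting modules of level $\leq n$, lying in degrees $[-n,n]$, such that $m_P(X)$ has zero differential for all indecomposable $P\in\J$. Then
\[\St\otimes\bigoplus_iX^i\ \Big|\ \St\otimes Z\otimes(\Sigma M')^{(1)}\]
for some module $M'$ of level $\leq Cn$ with $\dim M'\leq Q_2\big(\dim H^*(X)+\sum_ic(X^i)\big)$.
\end{prop}

\begin{proof}
Write $X^i=T_i\oplus P_i$, where $P_i\in\J$ and $T_i$ has no non-zero summand in $\J$. Let $R'$ be the cone of $k\to R$. Then $R'\otimes P_i$ is contractible and $m_P^j(R'\otimes T_i)=b_P^j(T_i)$. The exact sequence $m_P^{i-1}(R'\otimes X)\to m_P^i(X)\to b_P^i(X)$ gives
\[[P_i:P]=\dim m_P^i(X)\leq\sum_a\dim b_P^{i-1-a}(T_a)+\sum_a\dim b_P^{i-a}(H^a(X)).\]
Moreover $\dim b_P^0(X^i)=[P_i:P]+\dim b_P^0(T_i)$. All the upper indices of $b_P$ that occur are at most $2n$. Put $M=H^*(X)\oplus\bigoplus_iT_i^\sharp$. Lemmas \ref{lem:sharp} and \ref{lem:b} yield
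\[\sum_i\dim b_P^0(X^i)\leq Cn\,[\Sigma(\St\otimes N\otimes M):P].\]
Now apply Lemma \ref{lem:approx} to $\bigoplus_iX^i$ and Lemma \ref{lem:twist} to $(N\otimes M)^{\oplus Cn}$, and take $Z=\St\otimes Z_0$.
\end{proof}

\begin{theo}\label{thm:reduction}
Let $e\geq2$. Assume that $c(\Sigma M)\leq Q_e\dim M$ for all $n$ and all modules $M$ of level $\leq n$. Then $\dim\Sigma M\leq Q_{e+1}\dim M$ for all such $M$.
\end{theo}

\begin{proof}
We may assume that $G$ is not a torus. Applying Proposition \ref{prop:step} repeatedly to minimal complexes, we obtain modules $M_0=M,M_1,M_2,\dots$ such that $M_j$ has level $\leq C^jn$ and
\[\dim M_{j+1}\leq Q_e(C^jn)\dim M_j,\qquad\St\otimes\Sigma M_j\mid\St\otimes Z\otimes(\Sigma M_{j+1})^{(1)}.\]
Put $\St_s=\bigotimes_{j<s}\St^{(j)}$ and $Z_s=\bigotimes_{j<s}Z^{(j)}$ for $s\geq1$. Induction on $s$ gives
\begin{equation}\label{eq:iterate}
\St_s\otimes\Sigma M\ \big|\ \St_s\otimes Z_s\otimes(\Sigma M_s)^{(s)}.
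\end{equation}

Let $h>0$ be the sum of the heights of the positive roots. The heights of differences of weights on the left-hand side are at most $(p^s-1)h+Cn$. Choose $s\leq C\log n$ so that this is less than $(p^{s+1}-1)h$. If $U$ is the group of upper unitriangular matrices in $G$, the socle of the distribution algebra of $U_{s+1}$ has weight of height $(p^{s+1}-1)h$, so it acts as zero on the left-hand side. That side therefore has no non-zero projective summand over $G_{s+1}$.

If $W$ is a projective $G_1$-module, then $\St_s\otimes W^{(s)}$ is a projective $G_{s+1}$-module. Comparing the cores of the two sides of \eqref{eq:iterate} over $G_{s+1}$, we obtain
\[\dim\Sigma M\leq(\dim Z)^s\,c(\Sigma M_s)\leq(\dim Z)^s\,Q_e(C^sn)^{s+1}\dim M.\]
Since $s\leq C\log n$, the right-hand side is at most $Q_{e+1}\dim M$.
\end{proof}

\section{Tilting modules for $\GL_3$ in odd characteristic}\label{sec:three}

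In this section $G=\GL_3$, $p$ is odd, and $H=\GL_2\times\GL_1$ is the standard Levi subgroup. Put $q=e^{\pi i/p}$ and $[a]=(q^a-q^{-a})/(q-q^{-1})$. For a module $M$, define
\[\phi(M)=(\ch M)(q,q^{-1},z)\in\mathbb R[z^{\pm1}],\qquad\nu(M)=\tfrac12(2-[2])\,\phi(M)|_{z=1}.\]

Tilting $G$-modules restrict to tilting $H$-modules. Call the indecomposable tilting module $T_H(\mu)$ \emph{small} if $\mu_1-\mu_2\leq p-2$. It then has dimension less than $p$ and $\phi(T_H(\mu))=[\mu_1-\mu_2+1]z^{\mu_3}$, with coefficient at least $1$. The others are $H_1$-projective and have $\phi=0$. Since all roots of $G$ are conjugate, Proposition \ref{prop:core} shows that
\begin{equation}\label{eq:cnu}
c(T)\leq Q_1\,\nu(T)\quad\text{for every tilting module $T$ of level $\leq n$.}
\end{equation}

We write $l=\lambda+(2,1,0)$ and $\chi(l)=\ch\Delta(\lambda)$, and extend $\chi$ antisymmetrically to $\mathbb Z^3$. Weyl's formula gives
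\begin{equation}\label{eq:Weyl}
\phi(\chi(u,v,w))=\frac{[v-w]z^u-[u-w]z^v+[u-v]z^w}{1-[2]z+z^2}.
\end{equation}
The linkage class of $\lambda$ is determined by $\sum l_i$ and the multiset of residues of the $l_i$ modulo $p$. We call it \emph{subregular} if this multiset is $\{r,r,s\}$ with $r\not\equiv s$, and then we put $\sigma=|[r-s]|$. We treat these classes first.

\begin{lemma}\label{lem:nu}
If $\lambda$ is in a subregular class, then $\nu(T(\lambda))\leq\sigma$.
\end{lemma}

\begin{proof}
The characters in the class are combinations of the $\chi(u,v,w)$ with $u\equiv s$ and $v\equiv w\equiv r$. If $v-w=jp$, then \eqref{eq:Weyl} gives $\nu(\chi(u,v,w))=\frac12(1-(-1)^j)[u-v]$. Two functors preserve the ratio $\nu/\sigma$.
\begin{enumerate}[(a)]
\item If $s-1\not\equiv r$, tensor with $V^*$ and project to the class $\{r,r,s-1\}$, where $V$ is the natural module. This sends $\chi(u,v,w)$ to $\chi(u-1,v,w)$, and $[u-1-v]$ has the same sign as $[u-v]$.
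\item If $s\equiv r+1$, tensor with $V$ and project to the class $\{r,r+1,r+1\}$. Both classes have $\sigma=1$, and $\chi(u,v,w)$ is sent to $\chi(u,v+1,w)+\chi(u,v,w+1)$. If $u-v-1=ip$, the value of $2\nu$ on this sum is
\[(-1)^j\big(1-(-1)^i\big)+(-1)^i-(-1)^j=(-1)^i\big(1-(-1)^j\big)=2\nu(\chi(u,v,w)).\]
\end{enumerate}

Put $a=l_1-l_2$ and $b=l_2-l_3$. If $a,b\geq p$, then $T(\lambda)\in\J$ and $\nu=0$. By duality we may therefore assume that $b<p$, so that $p$ divides $a$ or $a+b$. These pairs $(a,b)$ form the path
\[(1,p-1),(2,p-2),\dots,(p-1,1),\ (p,1),\dots,(p,p-1),\ (p+1,p-1),\dots,(2p-1,1),\ (2p,1),\dots\]
At its first point $T(\lambda)=\Delta(\lambda)$ and $\nu=\sigma=1$. The steps $(1,-1)$ and $(0,1)$ stay in one facet, so (a) is a translation equivalence taking one indecomposable tilting module to the next \cite[II.7.9]{Ja}. The steps $(1,0)$ add the highest weight of $V$, so the next module is a summand of the image of the previous one under (b). As $\nu$ is non-negative on tilting modules, the lemma follows by induction.
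\end{proof}

\begin{prop}\label{prop:subreg}
If $\lambda$ is in a subregular class, then $\Sigma\Delta(\lambda)$ has at most $\dim\Delta(\lambda)$ indecomposable summands outside $\J$, counted with multiplicity.
\end{prop}

\begin{proof}
We have $(1+z^p)/(1-[2]z+z^2)=\sum_{j=0}^{p-2}[j+1]z^j$. Hence \eqref{eq:Weyl} shows that an indecomposable tilting module $T$ in the class satisfies
\[\phi(T)=\sum_{t\equiv r}a_tz^t\big(1+[2]z+\dots+[p-1]z^{p-2}\big),\qquad\sum_ta_t=\nu(T)\leq\sigma.\]
Here $a_t$ is the coefficient of both $z^t$ and $z^{t+p-2}$, so $0\leq a_t\leq\sigma$. Let $\mathcal E$ be the set of small modules $S$ with $\phi(S)=\sigma z^t$ for some $t\equiv r$ or $r-2$. Each $S\in\mathcal E$ then occurs at most once as a summand of $T|_H$.

If $T=T(\mu)\notin\J$, then some $S\in\mathcal E$ does occur. Indeed, either $\mu_1-\mu_2\leq p-2$ or $\mu_2-\mu_3\leq p-2$, and we take $T_H(\mu_1,\mu_2,\mu_3)$ or $T_H(\mu_2,\mu_3,\mu_1)$ respectively. These are summands because their highest weights are extremal weights of $T$.

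Let $f\colon T\to T'$ be a map between indecomposable tilting modules in the class, with $m_S(f|_H)\neq0$ for some $S\in\mathcal E$. Contravariant duality fixes tilting modules and commutes with restriction to $H$, so there is also $f'\colon T'\to T$ with $m_S(f'|_H)\neq0$. The multiplicity spaces are one-dimensional, so $f'f$ is not nilpotent, and $f$ is an isomorphism.

Consequently, if $X$ is the minimal complex of $\Delta(\lambda)$, then $m_S(X|_H)$ has zero differential for every $S\in\mathcal E$. The number we want is therefore at most
\[\sum_{S\text{ small}}\ \sum_j\dim m_S^j(\Delta(\lambda)|_H).\]
The module $\Delta(\lambda)|_H$ has a Weyl filtration, and each factor contributes at most $1$ to this sum. Indeed, the minimal complex of a singular Weyl module for $H$ has $H_1$-projective terms, and so do those of its translates. The wall-crossing sequences \cite[II.7.19]{Ja} show that, modulo such complexes, a regular Weyl module for $H$ is a shift of a small module.
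\end{proof}

\begin{theo}\label{thm:three}
For $G=\GL_3$ and $p$ odd, every module $M$ of level $\leq n$ satisfies $\dim\Sigma M\leq Q_3\dim M$.
\end{theo}

\begin{proof}
We first show that $c(\Sigma\Delta(\lambda))\leq Q_1$ for $|\lambda|\leq n$. If the three residues are equal, every tilting module in the class lies in $\J$. If the class is subregular, we combine Proposition \ref{prop:subreg}, Lemma \ref{lem:nu} and \eqref{eq:cnu}. If $\lambda$ is in the lowest alcove, then $\Delta(\lambda)$ is tilting. For any other regular $\lambda$, wall-crossing gives an exact sequence
\[0\to\Delta(\lambda)\to Y\to\Delta(\lambda')\to0,\]
where $\lambda'<\lambda$ is dominant and lies in an adjacent alcove, and $Y\mid W\otimes\Delta(\mu)$ with $\mu$ subregular, $|\mu|\leq n+C$ and $W$ in a fixed finite set. By \eqref{eq:Sigma} we have $c(\Sigma\Delta(\lambda))\leq c(\Sigma\Delta(\lambda'))+Q_1$, and at most $Cn$ such steps lead to the lowest alcove.

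In $D^b(G)$, the module $M$ is an iterated extension of shifts of Weyl modules $\Delta(\lambda)$ with $|\lambda|\leq n$, each occurring $\dim\Ext^*_G(M,\nabla(\lambda))$ times. Lemma \ref{lem:coh} gives $c(\Sigma M)\leq Q_2\dim M$, and Theorem \ref{thm:reduction} applies.
\end{proof}

\section{Tilting modules in characteristic two}\label{sec:two}

In this section $p=2$. We pass from $\GL_d$ to products of smaller general linear groups by taking homology. The smallest of these products is the torus that appears in the description of the semisimplified tilting category in \cite{BEEO}.

Write $V=V_0\oplus(W\otimes k^2)$, and let $a,b$ be a basis of $k^2$. Let $x\in\mathfrak{gl}(V)$ send $w\otimes a$ to $w\otimes b$ and vanish on $V_0\oplus(W\otimes b)$. Then $x^2=0$ on every $\GL(V)$-module, and by the K\"unneth formula $F(M)=\ker x/\operatorname{im}x$ is a monoidal functor to $\GL(V_0)\times\GL(W)$-modules. For any vector space $U$ there is a natural isomorphism
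\begin{equation}\label{eq:Cartier}
F(\Lambda(V\otimes U))\cong\Lambda(V_0\otimes U)\otimes\Lambda\big((W\otimes U)^{(1)}\big),
\end{equation}
with $(W\otimes U)^{(1)}$ in degree $2$. Indeed, for $y\in W\otimes U$ the class of $(y\otimes a)\wedge(y\otimes b)$ is additive and Frobenius-semilinear in $y$, and has square zero. This defines an algebra map from right to left. By the K\"unneth formula it suffices to check bijectivity when $W\otimes U$ is one-dimensional, where it is clear.

Every indecomposable tilting module is a summand of a tensor product of exterior powers and a power of the determinant. Hence, after untwisting the action of $\GL(W)$, the functor $F$ takes tilting modules to tilting modules. It does not increase levels.

Let $\dd=(d_0,d_1,\dots)$ be a sequence of non-negative integers with $\sum2^rd_r=d$, and put $G_\dd=\prod_r\GL(V_r)$, where $\dim V_r=d_r$. Applying $F$ repeatedly, each time to the last factor, we obtain a monoidal functor $F_\dd$ from tilting $\GL_d$-modules to tilting $G_\dd$-modules, with
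\begin{equation}\label{eq:Fd}
F_\dd(\Lambda(V\otimes U))\cong\bigotimes_r\Lambda(V_r\otimes U^{(r)}).
\end{equation}
Here $V_r$ has degree $2^r$, and $F_{(d)}$ is the identity.

\begin{lemma}\label{lem:F}
Let $X$ be the minimal complex of a simple $\GL_d$-module $M$.
\begin{enumerate}[(i)]
\item We have $\dim H^*(F_\dd X)\leq\dim M$.
\item For every indecomposable $P$ in the class $\J$ of $G_\dd$, the complex $m_P(F_\dd X)$ has zero differential.
\item Let $\alpha$ be a root of $\GL(V_r)$, and let $\dd'$ be obtained from $\dd$ by subtracting $2$ from $d_r$ and adding $1$ to $d_{r+1}$. Then $c_\alpha(F_\dd T)=\dim F_{\dd'}T$ for every tilting module $T$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) It suffices to show that one application of $F$ does not increase the total cohomology of a bounded tilting complex $(Y,\partial)$. Let the multiplicative group act with weights $0,-1,1$ on $V_0$, $W\otimes a$ and $W\otimes b$. Then $x$ has weight $2$, and each $F(Y^i)$ has weight $0$ by \eqref{eq:Cartier}. Consider the differential $\partial+x$ on $\bigoplus Y^i$. Filtering by weight shows that its homology has dimension at most $\dim H^*(Y)$. Filtering by $i$ gives a spectral sequence with $E_2=H^*(FY)$. Its $j$-th differential has weight $-2(j-1)$, so it degenerates at $E_2$.

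(ii) Twisting by a power of the determinant, we may assume that all $X^i$ are polynomial, of the same degree $N$. Their indecomposable summands are then summands of $T=\Lambda^N(V\otimes U)$, where $\dim U\geq N$. By Howe duality \cite[Section 3]{Do}, \cite{AR}, the multiplicity space of $T(\mu)$ in $\Lambda(V_r\otimes U)$ is the simple $\GL(U)$-module $L(\mu')$, where $\mu'$ is the conjugate partition. If $P$ is the outer tensor product of the modules $T(\mu_r)$, then \eqref{eq:Fd} shows that $m_P(F_\dd T)$ is either zero or
\[\bigotimes_rL(\mu_r')^{(r)}.\]
As $P\in\J$, each $\mu_r$ has distinct parts, so each $\mu_r'$ is $2$-restricted. By Steinberg's theorem this tensor product is simple over $\GL(U)$, and therefore over $\End_{\GL(V)}(T)$. The radical of this algebra acts on it as zero, which proves (ii).

(iii) Both sides are additive and multiplicative in $T$, because $c_\alpha$ is the dimension of the homology of a root vector. Tilting modules are determined by their characters, so it suffices to compare the two sides on the $\Lambda^jV$. By \eqref{eq:Cartier} and \eqref{eq:Fd}, both have generating function $\prod_r(1+t^{2^r})^{d'_r}$.
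\end{proof}

\begin{theo}\label{thm:two}
For $G=\GL_d$ and $p=2$, every module $M$ of level $\leq n$ satisfies $\dim\Sigma M\leq Q_e\dim M$, where $e=\lfloor d/2\rfloor+2$.
\end{theo}

\begin{proof}
We use induction on $d$, the case $d=1$ being trivial. Let $d\geq2$. If $\dd\neq(d)$, then $d_r\leq\max(1,d-2)$ for all $r$. The simple $G_\dd$-modules are outer tensor products, so by induction and \eqref{eq:Sigma} we have $\dim\Sigma N\leq Q_{e-1}\dim N$ for all $G_\dd$-modules $N$ of level $\leq Cn$.

Let $M$ be simple of level $\leq n$, with minimal complex $X$, and put $s(\dd)=\sum_i\dim F_\dd X^i$. Proposition \ref{prop:core} and Lemma \ref{lem:F}(iii) give, for every $\dd$,
\begin{equation}\label{eq:tree}
\sum_ic(F_\dd X^i)\leq Q_1\sum_{\dd'}s(\dd'),
\end{equation}
where $\dd'$ runs over the sequences described in Lemma \ref{lem:F}(iii). By Lemmas \ref{lem:gfd} and \ref{lem:F}(ii), Proposition \ref{prop:step} applies to $F_\dd X$. Taking dimensions and using Lemma \ref{lem:F}(i), we get
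\[s(\dd)\leq Q_{e-1}\Big(\dim M+\sum_{\dd'}s(\dd')\Big)\qquad\text{for }\dd\neq(d).\]
Since $\sum d'_r<\sum d_r$, a second induction gives $s(\dd)\leq Q_{e-1}\dim M$ for all $\dd\neq(d)$.

Now \eqref{eq:tree} for $\dd=(d)$ reads $c(\Sigma M)\leq Q_{e-1}\dim M$. This extends to all modules by \eqref{eq:Sigma}, and Theorem \ref{thm:reduction} completes the proof.
\end{proof}

Taking $M=L(\lambda)$ in Theorems \ref{thm:three} and \ref{thm:two} gives the theorem stated in the introduction.

\section{Application to decomposition numbers and tensor powers}\label{sec:app}

Fix $d$ and $p$ with $d=3$ or $p=2$, and put $e=\lfloor d/2\rfloor+2$.

\begin{cor}\label{cor:dec}
If $\mu$ is a partition of $n$ with at most $d$ parts, then the Specht module $S^\mu$ has at most $\exp(C(\log n)^e)$ composition factors.
\end{cor}

\begin{proof}
If $D^\lambda$ is a composition factor, then $\lambda$ dominates $\mu$, so it has at most $d$ parts. By \cite{Do,Er}, the decomposition number $[S^\mu:D^\lambda]$ is the multiplicity of $\nabla(\mu)$ in a good filtration of the $\GL_d$-module $T(\lambda)$. It is therefore at most $\dim T(\lambda)$, and there are at most $(n+1)^d$ choices for $\lambda$.
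\end{proof}

There are only finitely many $p$-cores with at most three parts, so a three-part partition of $p$-weight $w$ has size at most $pw+C$. For fixed $p$ and $w\geq2$, its decomposition numbers are thus at most $\exp(C(\log w)^3)$. This rules out the exponential growth discussed in the introduction.

\begin{cor}\label{cor:powers}
Let $M$ be a $d$-dimensional representation of a group or of an affine group scheme over $k$. Every indecomposable summand of $M^{\otimes a}\otimes(M^*)^{\otimes b}$ with $a+b\leq n$ has dimension at most $\exp(C(\log n)^e)$, where $C$ depends only on $d$ and $p$.
\end{cor}

\begin{proof}
This module is the restriction of a tilting $\GL(M)$-module of level $\leq n$. Apply the main theorem and the Krull--Schmidt theorem.
\end{proof}

We end with an invariant introduced by Benson \cite{Be}. Let $p=2$ and let $M$ be a module for a finite group. Then $\gamma_{\max}(M)$ is the upper limit of the $n$-th root of the \emph{total dimension} of the odd-dimensional indecomposable summands of $M^{\otimes n}$. Coulembier, Etingof and Ostrik \cite[Section 8]{CEO} proved that the corresponding growth rate $\delta(M)$ of the \emph{number} of these summands is an integer, and that it is additive and multiplicative in $M$.

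\begin{cor}
In characteristic two, $\gamma_{\max}=\delta$. In particular, $\gamma_{\max}$ defines a ring homomorphism from the Green ring of any finite group to $\mathbb Z$.
\end{cor}

\begin{proof}
By Corollary \ref{cor:powers}, the total dimension lies between the number of summands and $Q_e(n)$ times that number, and $Q_e(n)^{1/n}$ tends to $1$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AR} A.M. Adamovich and G.L. Rybnikov, Tilting modules for classical groups and Howe duality in positive characteristic, \emph{Transform. Groups} 1 (1996).
\bibitem{Be} D.J. Benson, Modular representation theory and commutative Banach algebras, \emph{Mem. Amer. Math. Soc.} 298 (2024), no. 1488.
\bibitem{BIKP} D.J. Benson, S.B. Iyengar, H. Krause and J. Pevtsova, Stratification for module categories of finite group schemes, \emph{J. Amer. Math. Soc.} 31 (2018).
\bibitem{BK} A.I. Bondal and M.M. Kapranov, Representable functors, Serre functors, and mutations, \emph{Math. USSR-Izv.} 35 (1990).
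\bibitem{BEEO} J. Brundan, I. Entova-Aizenbud, P. Etingof and V. Ostrik, Semisimplification of the category of tilting modules for $GL_n$, \emph{Adv. Math.} 375 (2020).
\bibitem{CP} J.F. Carlson and C. Peng, Relative projectivity and ideals in cohomology rings, \emph{J. Algebra} 183 (1996).
\bibitem{CPS} E. Cline, B. Parshall and L. Scott, On injective modules for infinitesimal algebraic groups, I, \emph{J. London Math. Soc.} 31 (1985).
\bibitem{CEO} K. Coulembier, P. Etingof and V. Ostrik, On Frobenius exact symmetric tensor categories, \emph{Ann. of Math.} 197 (2023).
\bibitem{Do} S. Donkin, On tilting modules for algebraic groups, \emph{Math. Z.} 212 (1993).
\bibitem{Er} K. Erdmann, Symmetric groups and quasi-hereditary algebras, in \emph{Finite dimensional algebras and related topics}, Kluwer, 1994.
\bibitem{EGST} K. Erdmann, E.L. Green, N. Snashall and R. Taillefer, Stable Green ring of the Drinfeld doubles of the generalised Taft algebras (corrections and new results), \emph{Algebr. Represent. Theory} 22 (2019).
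\bibitem{FP} E.M. Friedlander and B.J. Parshall, Support varieties for restricted Lie algebras, \emph{Invent. Math.} 86 (1986).
\bibitem{Gr} J. Gruber, On minimal tilting complexes in highest weight categories, \emph{Algebr. Represent. Theory} 26 (2023).
\bibitem{Ja} J.C. Jantzen, \emph{Representations of algebraic groups}, second edition, Amer. Math. Soc., 2003.
\bibitem{Je} L.T. Jensen, Correction of the Lusztig--Williamson billiards conjecture, preprint, 2021.
\bibitem{LW} G. Lusztig and G. Williamson, Billiards and tilting characters for $\mathrm{SL}_3$, \emph{SIGMA} 14 (2018), 015.
\bibitem{RW} S. Riche and G. Williamson, Smith--Treumann theory and the linkage principle, \emph{Publ. Math. IH\'ES} 136 (2022).
\bibitem{To} B. Totaro, Projective resolutions of representations of $\mathrm{GL}(n)$, \emph{J. Reine Angew. Math.} 482 (1997).
\bibitem{Tr} A. Troesch, Une r\'esolution injective des puissances sym\'etriques tordues, \emph{Ann. Inst. Fourier} 55 (2005).
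\end{thebibliography}

\end{document}
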